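# Reduction of singularities of 3-dimensional Poisson structures

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

*We prove that the singularities of any holomorphic Poisson structure in dimension 3 can be reduced by blow-ups that keep the Poisson structure holomorphic. At each singular point the reduced structure is either a monomial times a nonresonant logarithmic 2-vector, or a nonvanishing multiple of the Jacobian structure of a function of type $A$, $D$ or $E$. No Poisson modification removes points of the second kind. The Appendix contains the corresponding result for integrable 1-forms.*

## 1. Introduction and main results.

Dufour and Zhitomirskii [DZ] found a formal normal form for 3-dimensional Poisson structures with nonzero 1-jet. Loray [Lo] proved its analytic counterpart for integrable 1-forms. Singularities with zero 1-jet are much more varied, and they cannot be ignored, since irremovable singularities of arbitrarily high order exist ([CL], [DW]). For vector fields on a plane the same difficulty is met by Seidenberg's theorem [Se]: blow-ups split any singularity into a few standard ones.

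This paper proves such a theorem for 3-dimensional Poisson structures, with no assumption on their jets. The obstacle is that a 2-vector usually acquires a pole under a blow-up [Po]. Cano's theorem [Ca] reduces the singularities of the symplectic foliation, but its blow-ups in general destroy the Poisson structure. Lapointe, Matviichuk, Pym and Zupancic [LMPZ] recently used weighted blow-ups without poles to reduce the singularities of a given Poisson curve or surface in a threefold. Here we reduce the singularities of the Poisson structure itself.

All objects are holomorphic, unless they are called formal. Let $X$ be a 3-dimensional complex manifold, considered as a germ along a compact analytic subset $K$. For example, $X$ can be $(\mathbb C^3,0)$ or any compact threefold. Let $P$ be a Poisson structure that does not vanish identically on any component of $X$. In local coordinates we describe $P$ by the integrable 1-form
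$$\omega=\{y,z\}\,dx+\{z,x\}\,dy+\{x,y\}\,dz,$$
which is determined by $P$ up to a unit, i.e., a nonvanishing factor. We distinguish two classes of points.

1) A point is *simple* if in some formal coordinates
$$\omega=x^ay^bz^c\Big(A\frac{dx}x+B\frac{dy}y+C\frac{dz}z\Big),\tag{1.1}$$
where $a,b,c\ge0$ and $A,B,C$ are formal series such that
$$kA(0)+lB(0)+mC(0)\ne0\quad\text{for all positive integers }k,l,m.\tag{1.2}$$
In other words, $P$ is a monomial times
$$A\,y\partial_y\wedge z\partial_z+B\,z\partial_z\wedge x\partial_x+C\,x\partial_x\wedge y\partial_y .$$

2) A point is a *Du Val point* if $\omega$ is a unit times $df$, where in some coordinates $f$ is one of
$$z^2+y^2+x^{k+1}\ (k\ge1),\qquad z^2+xy^2+x^{k-1}\ (k\ge4),$$
$$z^2+y^3+x^4,\qquad z^2+y^3+x^3y,\qquad z^2+y^3+x^5.$$

**Theorem 1.1.** *There is a proper bimeromorphic map $\sigma:X'\to X$, an isomorphism over the set where $P\neq0$, with the following properties.*

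*a) The space $X'$ is smooth, except for finitely many isolated quotient singularities of order 2 or 3.*

*b) The structure $P$ lifts to a holomorphic Poisson structure $P'$ on $X'$. At the quotient singularities $P'$ does not vanish (in the uniformizing charts).*

*c) Every zero of $P'$ is a simple point or a Du Val point.*

*The map $\sigma$ is obtained by composing and gluing blow-ups of points, blow-ups of smooth curves, and blow-ups of points with weights $(1,1,2)$ or $(1,2,3)$. The Poisson structure stays holomorphic at each step.*

The second class cannot be omitted.

**Proposition 1.2.** *Let $\tau:Y\to X$ be a proper bimeromorphic map, with $Y$ normal, such that $P$ lifts to $Y$ without poles. Then $\tau$ is an isomorphism over a neighbourhood of each Du Val point.*

Weights cannot be omitted either. The structures with $\omega=d(z^2+y^4+x^4)$ and $\omega=d(z^2+y^3+x^6)$ belong to neither class, and any ordinary blow-up gives them a pole.

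The complexified singularity classes of [DZ] fit into the list as follows. The $so(3)$, $sl(2)$ and algebraically isolated $A$ singularities are the Du Val points of the first series. A hyperbolic $V$ singularity is simple unless the ratio of its eigenvalues is a positive rational number. An $N$ singularity with $\omega=z\,dz+(\lambda xy+\mu z)\,d(xy)$ and generic $\lambda,\mu$ is not simple, and one blow-up with weights $(1,1,2)$ reduces it.

A surface is called a *Poisson surface* if all Hamiltonian vector fields are tangent to it. The map $\sigma$ treats all Poisson surfaces at once.

**Corollary 1.3.** *The preimage under $\sigma$ of any Poisson surface in $X$ has normal crossings (in the uniformizing charts), except for Du Val singularities at Du Val points of $P'$.*

The proof uses Cano's theorem only through the existence of an ideal $J$ whose blow-up simplifies the foliation. We try to make $J$ principal by Hironaka's method of maximal contact [Hi], using only blow-ups that create no pole. The main point, proved in section 5, is that the process still terminates: if the blow-ups required by $J$ remain forbidden, then the foliation becomes simple without them. The singularities reached in this way are reduced in section 3. Points with nonzero 1-jet, which as a rule cannot be blown up at all without weights, are treated in section 4 by the normal form of [DZ] and [Lo].

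Section 2 glues the local reductions, in the manner of Hironaka's example of a nonprojective threefold. For this reason we do not claim that $\sigma$ is projective or canonical. The use of weights and quotient singularities in problems of this kind comes from [MP] and [LMPZ], and Du Val points already appear as an obstruction in [LMPZ].

## 2. Poisson blow-ups.

### 2.1. Elementary blow-ups and special curves.

Write $\omega=g\omega_0$, where the zero set of $\omega_0$ has codimension at least 2, and let $\mathcal F$ be the foliation $\omega_0=0$. An irreducible surface $f=0$ is *invariant* if $f$ divides $\omega_0\wedge df$. It is Poisson if and only if $f$ divides $\omega\wedge df$, i.e., if and only if it is invariant or lies in $\{g=0\}$.

Give the coordinates $x_i$ and their differentials nonnegative integer weights $w_i$, and denote the corresponding order by $\operatorname{ord}_w$. Suppose that
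$$\operatorname{ord}_w\omega\ge|w|=w_1+w_2+w_3.\tag{2.1}$$
In a chart of the blow-up with weights $w$, let $s=0$ be the exceptional surface. The pullback of $\omega$ is $s^{|w|}$ times a form with at most a logarithmic pole along $s=0$. The Jacobian of the blow-up is a unit times $s^{|w|-1}$, and the lifted structure is described by the pullback of $\omega$ divided by the Jacobian. So (2.1) implies that *the lifted structure is holomorphic and the exceptional surface is Poisson.* For $w=(1,1,1)$ condition (2.1) means that $j^1P=0$. A blow-up with positive weights depends only on a finite jet of the coordinates, so these may be formal.

Call a point *ordinary* if $\omega$ is a unit times $x^kdx$ or $y^kdx$, $k\ge0$, in some coordinates. Ordinary points are simple. The other points form an analytic set of dimension at most 1. It consists of

(i) the zeros of $\omega_0$;

(ii) the singular points of the reduced surface $\{g=0\}$;

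(iii) the points where $\mathcal F$ is tangent to a noninvariant component of $\{g=0\}$.

Fix a coherent ideal $J$ on $X$ with nonzero stalks; it will be chosen in section 5. Its pullbacks are also denoted by $J$. An irreducible curve is called *special* in two cases:

- it consists of nonordinary points;
- it lies in a noninvariant component of $\{g=0\}$, is tangent to $\mathcal F$, and $J$ is not principal along it.

Special curves form a locally finite family.

**Lemma 2.1.** *If $\Gamma=\{x=y=0\}$ is special, then (2.1) holds for $w=(1,1,0)$.*

**Proof.** In case (ii) we have $\operatorname{ord}_wg\ge2$. If $\Gamma$ lies in $\{g=0\}$ and is tangent to $\mathcal F$, then both $g$ and $\omega_0$ have positive order. There remains case (i). The curl $V$ of $\omega_0$ satisfies $i_V\omega_0=0$ and $i_Vd\omega_0=0$. So it preserves $\omega_0$ and is tangent to every curve of zeros of $\omega_0$. Hence
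$$i_Td\omega_0=0\quad\text{for every vector }T\text{ tangent to a curve of zeros of }\omega_0.\tag{2.2}$$
This says that the coefficient of $dz$ in $\omega_0$ belongs to $(x,y)^2$. $\square$

By an *elementary blow-up* we mean one of the following:

- the blow-up of a smooth special curve;
- the blow-up of a point where $j^1P=0$;
- the blow-up of a point with weights $(1,1,2)$ or $(1,2,3)$, provided that (2.1) holds and the lifted structure does not vanish at the resulting quotient singularities.

The quotient singularities correspond to the coordinate axes of weight 2 and 3. They are isolated and are never blown up again. A *model* is a space obtained from $X$ by finitely many elementary blow-ups and restrictions to open subsets. We keep the notation $P,\omega,\omega_0,g$ on all models.

### 2.2. Tame and simple points.

By an arc we mean a formal parametrized curve centered at the point under consideration. A form $(ct^k+\cdots)\,dt/t$ with $c\ne0$ has order $k$. We call a point, and the form $\omega$ at this point, *tame* if there is a formal meromorphic function $h\neq0$ such that
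$$\operatorname{ord}\gamma^*\omega=\operatorname{ord}\gamma^*h\tag{2.3}$$
for all arcs $\gamma$ not contained in a certain formal hypersurface. The notions of tame and simple forms also make sense on a plane.

Any nonzero meromorphic multiple of a tame form is tame. So is the pullback of a tame form by a formal map of generically maximal rank. Under an elementary blow-up $h$ is replaced by its pullback divided by the Jacobian.

**Lemma 2.2.** *At a tame point the following statements hold.*

*a) $h$ is a formal series without constant term, and $\omega$ restricts to zero on an arc if and only if $h$ does.*

*b) $\operatorname{ord}_w\omega=\operatorname{ord}_wh$ for all positive weights and all formal coordinates.*

*Moreover, a point is simple if and only if it is tame and the surface $h=0$ has normal crossings.*

**Proof.** a) The left side of (2.3) is positive. If $h$ had a pole, a high order perturbation of an arc in its polar surface would make the right side negative. The same kind of perturbation extends (2.3) to all arcs, with the value $\infty$ allowed.

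b) Let $\sum a_i\,dx_i/x_i$ be the initial part of $\omega$, of weight $e$. Take the arc $x_i=t^{2w_i}(c_i+c_i't)$ with generic $c_i,c_i'$. On it $h$ has order $2\operatorname{ord}_wh$. The form $\omega$ has order $2e$ if $\sum w_ia_i\ne0$, and order $2e+1$ otherwise. Therefore $\sum w_ia_i\ne0$ and $e=\operatorname{ord}_wh$.

A simple form is tame with $h=x^ay^bz^c$. Conversely, let $h$ be a monomial and write $\omega/h=\sum A_i\,dx_i/x_i$. By b) this form has order 0 for all positive weights, so the $A_i$ contain no negative powers. The inequality $\sum w_ia_i\ne0$ now gives (1.2). $\square$

**Lemma 2.3.** *At a simple point every branch of a special curve is a coordinate axis of (1.1). After its blow-up all points over the given point are simple.*

**Proof.** Suppose that a special branch $\Gamma$ is not an axis. Since $P$ vanishes on $\Gamma$, it lies in exactly one coordinate plane, say $x=0$. The surface $\{g=0\}$ is a union of coordinate planes, so (ii) does not hold along $\Gamma$.

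If $A(0)\ne0$, then $x=0$ is invariant and $\omega_0$ does not vanish along $\Gamma$, so $\Gamma$ is not special. Let $A(0)=0$. By (1.2) the form $\eta=B\,dy/y+C\,dz/z$ restricts to a nonzero form on $\Gamma$. If $x$ divides $A$, then $\Gamma$ is not tangent to $\mathcal F$ and is not special. Otherwise $x=0$ is invariant, so $\Gamma$ must be a curve of zeros of $A\,dx+x\eta$. But then $i_Td(A\,dx+x\eta)=-\eta(T)\,dx\ne0$, contrary to (2.2).

The second statement follows from Lemma 2.2, because $h$ remains a monomial up to a unit. $\square$

**Lemma 2.4.** *Let $\Gamma$ be a special branch at a simple point $p$. After shrinking, either all points of $\Gamma$ are simple, or near every point of $\Gamma\setminus\{p\}$ the form $\omega$ is a unit times the pullback of one and the same plane germ by a submersion that is constant on $\Gamma$.*

**Proof.** Let $\Gamma=\{x=y=0\}$. Suppose that $A|_\Gamma\ne0$. The formal vector field $Az\partial_z-Cx\partial_x$ annihilates $\omega$, is tangent to $\{g=0\}$, and does not vanish identically on $\Gamma$. The first two conditions define a coherent module, so there is a holomorphic vector field with the same three properties. Its flow preserves $\omega$ up to a unit. It is tangent to $\Gamma$: it preserves the nonordinary set, and a special curve of the second kind is the intersection of a leaf with $\{g=0\}$. This gives the second alternative. The case $B|_\Gamma\ne0$ is the same.

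Let $A|_\Gamma=B|_\Gamma=0$. Then $C$ is a unit, and we may take $C=1$. On the plane $x=0$ the integrability condition reads
$$yA_y=z(BA_z-AB_z).$$
Here $A$ and $B$ are divisible by $y$. Comparing the lowest powers of $y$, we get $A=0$ on this plane. Similarly $y$ divides $B$. So $\mathcal F$ is regular and transversal to $\Gamma\setminus\{p\}$. At the points of this curve $\omega$ is a unit times $x^ay^bdz$ in suitable coordinates, and it is simple. $\square$

### 2.3. Gluing.

To do $N$ *rounds* along a special curve $\Gamma$ means to blow up $\Gamma$, then to blow up all special curves that project onto $\Gamma$, and so on, $N$ times in all. We use this operation outside a discrete set, where the centers are smooth. It commutes with restriction to open subsets.

Let $U$ be an open subset of a model. A *reduction* of $U$ is a map $U'\to U$, obtained by composing and gluing elementary blow-ups, such that

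- every zero of $P$ on $U'$ is simple or Du Val;
- outside a discrete subset of $U$, the map consists in doing some number of rounds along each special curve.

A point is *reducible* if some neighbourhood of it has a reduction.

**Proposition 2.5.** *a) Simple points, Du Val points and points where $P\ne0$ are reducible.*

*b) If all points of a compact set are reducible, then a neighbourhood of this set has a reduction. The numbers of rounds can be any sufficiently large integers.*

*c) Let $\tau$ be an elementary blow-up of a neighbourhood of $p$, with $p$ in its center. If all points of $\tau^{-1}(p)$ are reducible, then $p$ is reducible.*

**Proof.** Consider a union of special curves all of whose singular points are simple points of $P$. By Lemma 2.3 its branches are smooth. Near each singular point blow up the branches one after another, and elsewhere blow up the whole curve. These maps glue, and only simple points lie over simple points. In this way we can add rounds to any reduction without shrinking $U$.

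a) Only the case of a simple point $p$ needs proof. Do $N$ rounds along each special branch as just described, shrinking the neighbourhood when necessary. All points over $p$ are simple. In the second alternative of Lemma 2.4, each round blows up all nonsimple points of the transversal plane form. By Seidenberg's theorem and the resolution of plane curves, none is left when $N$ is large. Points near $p$ outside the special curves are ordinary.

b) Cover the set by finitely many open sets, each relatively compact in a set that has a reduction. Add rounds until their number along each special curve is the prescribed one. Now the reductions agree on the overlaps, except over finitely many points. Keep each such point in one of the open sets and delete it from the others. Then the reductions glue.

c) Apply b) to $\tau^{-1}(p)$. If $\tau$ is the blow-up of a curve $\Gamma$, prescribe $N-1$ rounds along the special curves that project onto $\Gamma$. Prescribe $N$ rounds along all other special curves. The composition with $\tau$ is a reduction near $p$. $\square$

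We will use c) in the following form: *after any elementary blow-up, there is an irreducible point over each irreducible point.* Here and below "irreducible", applied to a point, means "not reducible".

## 3. Tame singularities.

**Proposition 3.1.** *Every tame point is reducible.*

At a tame point let $S$ be the reduced formal surface $h=0$. By Lemma 2.2 its components are exactly the formal Poisson surfaces through the point. An elementary blow-up replaces $S$ by its preimage. We have to give $S$ normal crossings.

**Lemma 3.2.** *Let $S$ be singular along a formal curve $\Gamma$ that is not special. Then exactly two components of $S$ contain $\Gamma$, and generically along $\Gamma$ they are smooth and transversal.*

**Proof.** The form $\omega_0$ does not vanish along $\Gamma$, so some vector field annihilating $\omega_0$ is not tangent to $\Gamma$. Such vector fields preserve the singular locus of the union of the invariant components of $S$. Hence this union is not singular along $\Gamma$. The noninvariant components lie in $\{g=0\}$, which is not singular along $\Gamma$ either. So there is one component of each kind. They are transversal because (iii) does not hold along $\Gamma$. $\square$

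**Proof of Proposition 3.1.** Consider partitions $S=S_0\cup D_1\cup D_2$ of the components of $S$ with the following properties. The surface $D_1\cup D_2$ has normal crossings. In some formal coordinates $D_2\subset\{xy=0\}$, and $S_0\cup D_1$ has the equation
$$z^e+a_2(x,y)z^{e-2}+\cdots+a_e(x,y)=0,\qquad\operatorname{ord}a_i\ge i.\tag{3.1}$$
Let $d$ be the multiplicity of $S_0$. By the preparation theorem, any splitting $S=S_0\cup D$, where $D$ has normal crossings, gives such a partition with $D_1=D$.

Suppose that the proposition is false. Choose an irreducible tame point $p$ of a model, and a partition at $p$, with lexicographically minimal $(d,e)$. Then $d\ge1$ and $e\ge2$, since otherwise $p$ is simple.

We will only use blow-ups, written in the coordinates of (3.1), for which $\operatorname{ord}_wa_i\ge iw_z$ for all $i$. After such a blow-up take the strict transforms of $S_0,D_1,D_2$, and add the exceptional surface to $D_2$. The surface $D_1\cup D_2$ still has normal crossings. The strict transform of a monic factor of (3.1) is monic of the same degree, so $d$ and $e$ do not increase.

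If $d$ drops, we move $D_2$ into $D_1$ and get a partition with smaller $d$. If only $e$ drops, some components of $D_1$ have left the point, and a shift $z\mapsto z+c(x,y)$ restores (3.1). By minimality, any irreducible point over $p$ has the same pair $(d,e)$. It lies on the strict transform of $z=0$, because (3.1) has no term in $z^{e-1}$. We may replace $p$ by this point.

*Step 1: we may assume that $D_2\ne\emptyset$.* If $j^1P=0$, blow up the point. Otherwise $\operatorname{ord}h=2$ by Lemma 2.2. Then $D_2$ is empty and, up to a unit, $h=z^2+f(x,y)$ with $f\ne0$. We use the classification of functions of small order [AGV].

If $\operatorname{ord}f\ge4$, blow up with weights $(1,1,2)$.

If $\operatorname{ord}f=3$ and the cubic part of $f$ is a cube, then $f$ is a unit times $y^3+a(x)y+b(x)$ in suitable coordinates. If $\operatorname{ord}a\ge4$ and $\operatorname{ord}b\ge6$, blow up with weights $(1,2,3)$. Otherwise $h$ has type $E_6$, $E_7$ or $E_8$.

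Both weighted blow-ups are elementary. Indeed, (2.1) follows from Lemma 2.2 b). The initial part of $h$ does not vanish on the axes of weight 2 and 3. So at the quotient singularities the new function $h$ has order 1, and $P\ne0$ there.

If $\operatorname{ord}f=3$ and the cubic part is not a cube, then either $h$ has type $D_k$, or we may take $f=xy^2$. In the latter case the curve $y=z=0$ is special by Lemma 3.2, and we blow it up.

If $\operatorname{ord}f=2$, then either $S$ has normal crossings, which is excluded, or $h$ has type $A_k$.

It remains to exclude the types $A$, $D$, $E$. Since $h$ has an isolated singularity and divides $\omega\wedge dh$, the division lemma [Sa] gives $\omega=a\,dh+h\beta$. By (2.3), $a$ is a unit. A curve of zeros of $\omega$ would lie in $S$ by Lemma 2.2, and $dh$ would vanish along it. So the zero of $\omega$ is isolated. By Malgrange's theorem [Ma], $\omega$ is a unit times $dH$, where $H$ is holomorphic and $H(p)=0$. By (2.3), $H/h$ is a unit. Thus $p$ is a Du Val point, which is reducible.

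*Step 2.* From now on $D_2\ne\emptyset$, so $\operatorname{ord}h\ge3$ and the point can always be blown up. Blow it up repeatedly, each time passing to an irreducible point. After finitely many steps the ideal generated by the series $a_i^{e!/i}$ is generated by a monomial $(x^\alpha y^\beta)^{e!}$, in coordinates for which $D_2\subset\{xy=0\}$. This ideal is nonzero because $S$ is reduced. The multiplicity is $e$ exactly when $\alpha+\beta\ge1$.

If $\alpha\ge1$, the blow-up of the curve $x=z=0$ replaces $(\alpha,\beta)$ by $(\alpha-1,\beta)$. The blow-up of the point replaces it by one of
$$(\alpha+\beta-1,\ \beta),\qquad(\alpha,\ \alpha+\beta-1),\qquad(\alpha+\beta-1,\ 0).\tag{3.2}$$

Name the coordinates so that $x=0$ lies in $D_2$. If $\alpha\ge1$, then $S$ has multiplicity at least 3 along $x=z=0$. This curve is special by Lemma 3.2, and we blow it up.

Let $\alpha<1\le\beta$. We claim that the curve $y=z=0$ is special. If it is not, then by Lemma 3.2 we have $e=2$, the plane $y=0$ does not lie in $S$, and $z^2+a_2$ has two factors which are transversal along the curve. Hence $\alpha$ is an integer and $\beta=1$. So $\alpha=0$ and $S$ has normal crossings, a contradiction. Therefore we can blow up this curve.

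If $\alpha,\beta<1$, we blow up the point.

In all three cases $\alpha+\beta$ decreases by at least $1/e!$. This cannot go on forever. $\square$

**Proof of Proposition 1.2.** Near a Du Val point $\omega$ is a unit times $df$, and every level surface of $f$ is smooth or has a Du Val singularity. If $\tau$ is not an isomorphism there, it has an exceptional divisor $E$. Let $a\ge1$ be the order of the Jacobian of $\tau$ along $E$. If $f$ is not constant on $E$, the lifted structure has order $-a$ along $E$. If $f-c$ vanishes on $E$ to order $m\ge1$, the lifted structure has order $m-1-a$. This number is negative, because the pair $(X,\{f=c\})$ is purely log terminal by inversion of adjunction ([KM], Theorem 5.50). In both cases we get a pole. $\square$

## 4. Singularities with nonzero 1-jet.

**Proposition 4.1.** *A point at which the 1-jet of $\omega_0$ is nonzero is reducible.*

Note that the condition concerns $\omega_0$, and the factor $g$ is arbitrary. We first treat a particular case.

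**Lemma 4.2.** *Let $\beta(t,v)$ be a formal plane form with invariant line $t=0$. Assume that $\beta$ is nonsingular, or has an isolated singularity whose dual vector field has a nonnilpotent linear part. Suppose that in formal coordinates at $p$ the form $\omega$ is a meromorphic multiple of the pullback of $\beta$ by $t=m(x,y)$, $v=z$, where $m$ is a nonconstant monomial. Then $p$ is reducible.*

**Proof.** We use the Poincaré–Dulac normal form. Unless the ratio of the eigenvalues is a positive rational number, $\beta$ is simple. Then $p$ is tame and Proposition 3.1 applies. In the remaining case, after a change of coordinates preserving the line $t=0$, the form $\beta$ is proportional to
$$d(v^q/t^r)\qquad\text{or}\qquad d(v/t^r)-dt/t.$$
After a change of $x,y,z$ we still have $t=m$ and $v=z$.

In the first case $\mathcal F$ has a first integral $R$ which is a Laurent monomial. If two variables have exponents of opposite signs, their two planes are invariant. So the axis where they meet consists of zeros of $\omega_0$, and we may blow it up. Always choose a pair containing an exponent of the largest absolute value. At a point over the center, either $R$ becomes regular or it is again a Laurent monomial, and one or both exponents of the pair are replaced by their sum. This process is the usual Euclidean algorithm and terminates. At its end $R$ or $1/R$ is regular, and the point is tame.

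In the second case $\omega$ is proportional to $dR-dm/m$, where $R=z/M$ and $M$ is a monomial in the variables of $m$. If $x$ divides $M$, then $\omega_0$ vanishes on $x=z=0$, and we blow up this curve. At a point over it, either we have the same form with $M$ of lower degree, or $R$ is regular, or $1/R$ is regular and vanishes. If $R$ is regular, $dR-dm/m$ has order 0 on all generic arcs. If $1/R$ vanishes, the same holds for $dR/R-R^{-1}dm/m$. So after finitely many steps all points are tame.

In both cases the lemma follows from Propositions 3.1 and 2.5 c). $\square$

**Proof of Proposition 4.1.** If $\omega_0(p)\ne0$, the point is tame. Let $\omega_0(p)=0$.

If $d\omega_0(p)\ne0$, then by Kupka's theorem [Ku] the foliation is the pullback, by a submersion, of a plane foliation whose linear part has nonzero trace. The plane foliation has a smooth formal separatrix, and Lemma 4.2 applies with $m=x$.

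Let $d\omega_0(p)=0$. By the normal form of [DZ], in the holomorphic version of [Lo], $\omega_0$ is a unit times $z\,dz+df_0+z\,df_1$, where $f_0,f_1$ depend on $x,y$ only and $df_0\wedge df_1=0$. By [MM] these two functions factor through one function $\varphi(x,y)$ vanishing at the origin. So $\omega$ is a multiple of the pullback, by $t=\varphi(x,y)$, of
$$\lambda=z\,dz+dF(t)+z\,dG(t),\qquad F(0)=G(0)=0.$$
Here $F\ne0$ and $\varphi\ne0$, since $z$ does not divide $\omega_0$. Put $\nu=\min(\frac12\operatorname{ord}F,\ \operatorname{ord}G)$.

When $\nu$ is an integer, the substitution $z=t^\nu v$ gives
$$\lambda=t^{2\nu-1}\beta,\qquad\beta=tv\,dv+\big(Q(v)+t(\cdots)\big)dt,\qquad Q=\nu v^2+bv+a,\tag{4.1}$$
with $(a,b)\ne(0,0)$. The singular points of $\beta$ on the invariant line $t=0$ are the roots $v_0$ of $Q$. The eigenvalues there are $v_0$ and $-Q'(v_0)$, and they are not both zero. Note also that
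$$\lambda\text{ has order }2\operatorname{ord}z\text{ on every arc with }\operatorname{ord}z<\nu\operatorname{ord}t.\tag{4.2}$$

*The case where $\nu$ is not an integer.* Put $t=s^2$ and apply (4.1) in the variables $s,z$, with the odd exponent $n=2\nu$. Then $b=0$, and the two singular points are saddles. Let $v=v_\pm(s)$ be their separatrices transversal to $s=0$. The change $s\mapsto-s$ interchanges the two factors of
$$H=(z-s^nv_+)(z-s^nv_-),$$
so $H$ is a series in $t,z$. We claim that $\lambda$ and $H$ have the same order on generic arcs. After a reparametrization any arc lifts to the $(s,z)$ plane. If $v$ has a finite limit on it, the claim follows from (4.1), since $\beta$ is simple at all points of $s=0$. If $v$ tends to infinity, it follows from (4.2). Thus $\lambda$ is tame, and so is $p$.

*The case where $\nu$ is an integer.* Put $u=\varphi^\nu$. We will make elementary blow-ups after which, in the charts that meet the strict transform of $z=0$, there are coordinates $x,y,z_1$ with
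$$z=Mz_1,\qquad u=Mu_1(x,y).$$
Here $M$ is a monomial in $x,y$ whose factors define exceptional surfaces. Initially $M=1$. The pullback of $\lambda$ is $M^2\theta$, where
$$\theta=z_1dz_1+z_1^2\frac{dM}M+(A_1u_1+B_1z_1)\Big(du_1+u_1\frac{dM}M\Big)$$
and $A_1\ne0$, $B_1$ are series in $x,y$.

Write $\omega=\rho\theta$. The coefficient of $dz_1$ in $\omega$ is $\rho z_1$, and $z_1$ does not divide $\theta$. So $\rho$ is regular. It is divisible by each variable in $M$, because exceptional surfaces are Poisson. In the same way $\omega_0$ is a regular multiple of $\theta$.

Consider a point where $z_1=u_1=0$. There $\theta$ has order at least 2. Suppose that the curve $u=0$ in the $(x,y)$ plane does not have normal crossings. If $\rho$ is not a unit, then $j^1P=0$ and we blow up the point. If $\rho$ is a unit, then $M=1$ and $\operatorname{ord}u\ge2$, and we blow up with weights $(1,1,2)$. This blow-up is elementary, since $\operatorname{ord}_w\theta=4$ and the initial part of $\theta$ contains $z_1dz_1$. Both operations induce the ordinary blow-up of the plane $z_1=0$. So after finitely many steps $u$ is a monomial times a unit.

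Now, if $x$ divides $u_1$, then $\omega_0$ vanishes on the curve $x=z_1=0$. Blowing it up lowers the degree of $u_1$.

By Proposition 2.5 c) it remains to consider the points where this process stops. Apart from the quotient singularities, they are of two kinds. At a point of the first kind $u/z$ is regular and vanishes. Such a point is tame by (4.2). At a point of the second kind $u_1$ is a unit. There $\varphi$ is a monomial times a unit, and $v=z/u=z_1/u_1$, minus its value at the point, completes $x,y$ to a coordinate system. By (4.1), Lemma 4.2 applies. $\square$

## 5. Proof of Theorem 1.1.

We use the following theorem of Cano [Ca]. For any codimension one foliation on a smooth 3-dimensional germ along a compact analytic set, there is a finite composition $\tilde X\to X$ of blow-ups with smooth centers with the following property. At every point of $\tilde X$ the foliation is given, in formal coordinates, by one of the forms
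$$\sum_{i=1}^r\lambda_i\frac{dx_i}{x_i},\qquad\sum_{i=1}^kp_i\frac{dx_i}{x_i}+\psi(x_1^{p_1}\cdots x_k^{p_k})\sum_{i=2}^r\lambda_i\frac{dx_i}{x_i},\qquad1\le k\le r\le3.$$
In the first form the $\lambda_i$ satisfy no nontrivial linear relation with nonnegative integer coefficients. In the second the $p_i$ are positive integers and $\psi(0)=0$.

All these forms are tame, with $h=1$. Near $K$ the map $\tilde X\to X$ is the blow-up of a coherent ideal, which we take as $J$. If $J$ is principal at a point of a model, then near this point the model maps to $\tilde X$. Hence the point is tame.

**Lemma 5.1.** *Let $\Gamma$ be a smooth formal curve that does not consist of zeros of $\omega_0$. Blow up $n$ times the point lying on the strict transform of $\Gamma$. For large $n$ the form $\omega_0$ at the last point has nonzero 1-jet.*

**Proof.** Let $\Gamma=\{y=z=0\}$. The $n$ blow-ups are given by $(x,y,z)\mapsto(x,x^ny,x^nz)$. If $\omega_0$ restricts to a nonzero form on $\Gamma$, then for large $n$ its pullback is a power of $x$ times a nonvanishing form. Otherwise
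$$\omega_0=b(x)\,dy+c(x)\,dz+\big(p(x)y+q(x)z\big)dx+\cdots,\qquad(b,c)\ne(0,0),$$
and the pullback is $x^{n-1}$ times
$$x(b\,dy+c\,dz)+\big((nb+xp)y+(nc+xq)z\big)dx+x^n(\cdots).$$
Divide by the largest power of $x$ dividing $xb$, $xc$, $nb+xp$ and $nc+xq$. This power is bounded independently of $n$. So for large $n$ the quotient is a regular form with nonzero 1-jet. $\square$

By Proposition 2.5 b) it suffices to show that every point of every model is reducible. At a given point write $J$ as the product of a principal ideal and an ideal $I$ with no common factor. Suppose that irreducible points exist, and choose one, $q_0$, for which the order $d$ of $I$ is minimal. By Proposition 3.1 we have $d\ge1$. By Proposition 4.1 the 1-jet of $\omega_0$ vanishes at every irreducible point. In particular, *any irreducible point can be blown up.*

*Step 1: the surface of maximal contact.* Choose formal coordinates in which $I$ contains an element
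$$z^d+a_2(x,y)z^{d-2}+\cdots+a_d(x,y).$$
Expand a finite system of generators of $I$, containing this element, as $\sum_jb_j(x,y)z^j$. Let $\mathcal C$ be the ideal generated by all the series $b_j^{d!/(d-j)}$ with $j<d$. It is nonzero, because $z$ does not divide $I$.

Blow up the point, or a coordinate axis in $z=0$ along which $I$ has order $d$. The new ideal $I$ is the pullback divided by the $d$-th power of the exceptional equation. Its order is at most $d$, and it is less than $d$ outside the strict transform of $z=0$. By minimality, the irreducible points over the given point lie on this strict transform, and $I$ has order $d$ there. The new ideal $\mathcal C$ is the pullback divided by the $d!$-th power of the exceptional equation.

*Step 2: preparation.* By successive blow-ups of points we get an infinite sequence $q_0,q_1,\dots$ of irreducible points. There are two possibilities.

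The first is that infinitely many $q_n$ lie on two exceptional surfaces of the sequence. We then consider only these $n$, and choose coordinates in which the two surfaces are $x=0$ and $y=0$.

The second is that from some index on the points follow a smooth formal curve in the surface $z=0$, transversal to the exceptional surface. By Lemma 5.1 this curve consists of zeros of $\omega_0$, so it is special. We choose coordinates in which it is $y=z=0$ and the exceptional surface is $x=0$.

In both cases, for large $n$ the following conditions hold at $q_n$.

(a) The ideal $\mathcal C$ is generated by a monomial $(x^\alpha y^\beta)^{d!}$, with $\alpha+\beta\ge1$.

(b) The restriction of $\omega_0$ to $z=0$ is either zero, or a monomial times a form $\eta=A\,dx/x+B\,dy/y$ such that $kA(0)+lB(0)\ne0$ for all positive integers $k,l$.

(c) If $\alpha>0$, then the plane $x=0$ is Poisson or the curve $x=z=0$ is special. The same holds for $\beta$ and $y$.

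Condition (a) follows from the principalization of ideals on a surface, and (b) from Seidenberg's theorem and the resolution of plane curves. All three conditions persist, at the irreducible points, under the blow-ups used below.

*Step 3: the two defects.* If the restriction in (b) is nonzero, we can write
$$\omega_0=x^ay^b\big(x^\delta y^\varepsilon\eta+z\xi\big),\qquad a,b,\delta,\varepsilon\ge0,\tag{5.1}$$
where $\xi$ is a combination of $dx/x$, $dy/y$, $dz/z$ with regular coefficients. We take $a,b$ maximal. Thus $x$ does not divide these three coefficients if $\delta>0$, and $y$ does not divide them if $\varepsilon>0$. If the restriction is zero, we use (5.1) without the term in $\eta$ and put $\delta=\varepsilon=\infty$.

If $\delta=\varepsilon=0$, then $\omega_0$ is simple, so the point is tame. Therefore
$$\delta+\varepsilon\ge1\quad\text{at an irreducible point.}\tag{5.2}$$

We claim that *if $\alpha\ge1$ and $\delta\ge1$, then the curve $\Gamma=\{x=z=0\}$ is special.* Since $\alpha\ge1$, the ideal $I$ has order $d$ along $\Gamma$. So $\Gamma$ is convergent and $J$ is not principal along it. By (c) we may assume that the plane $x=0$ is Poisson.

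Suppose that the coefficient of $dx/x$ in $\xi$ is not divisible by $x$. Then $a\ge1$, because $\omega_0$ is regular. Hence $\omega_0$ vanishes on $\Gamma$, and $\Gamma$ is special.

Suppose that this coefficient is divisible by $x$. Then the bracket in (5.1) has no pole along $x=0$. It restricts to a nonzero form on this plane and to zero on $\Gamma$. So the plane is not invariant, and $\Gamma$ is tangent to $\mathcal F$. A noninvariant Poisson surface lies in $\{g=0\}$, so $\Gamma$ is special again. The claim is proved, and it also holds for $y,\beta,\varepsilon$.

*Step 4: termination.* We continue to pass from an irreducible point to an irreducible point over it, by the following rule.

- If $\alpha\ge1$ and $\delta\ge1$, blow up the curve $x=z=0$.
- If not, but $\beta\ge1$ and $\varepsilon\ge1$, blow up the curve $y=z=0$.
- In all other cases call the point *blocked* and blow it up.

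The blow-up of $x=z=0$ lowers $\alpha$ by 1, preserves $\beta$, and does not increase $\delta$ or $\varepsilon$. The same is true with the roles of $x$ and $y$ exchanged. So infinitely many blocked points occur.

The blow-up of a point changes $(\alpha,\beta)$ according to (3.2). By (5.1), the defect of the new exceptional surface is at most $\delta+\varepsilon-1$. The defect of a surviving coordinate plane does not increase.

Consider a blocked point with $\max(\alpha,\beta)\ge1$, say $\beta\ge1$. Then $\varepsilon=0$. So $\delta$ is finite, and $\delta\ge1$ by (5.2). Since the point is blocked, $\alpha<1$. There are two cases.

If the next point lies on the strict transform of $y=0$, then $\beta$ is unchanged, $\varepsilon$ is still 0, and $\delta$ has decreased. At the next blocked point we again have $\alpha<1$. So $\max(\alpha,\beta)$ is the same and $\delta+\varepsilon$ is smaller.

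If the next point does not lie on this strict transform, its exponents are $\alpha+\beta-1$ and either $\alpha$ or 0. They are less than $\beta$. So at the next blocked point $\max(\alpha,\beta)$ is smaller.

Thus the pair $(\max(\alpha,\beta),\ \delta+\varepsilon)$ decreases lexicographically from one blocked point to the next. Since $d!\,\alpha$ and $d!\,\beta$ are nonnegative integers, we eventually reach $\alpha,\beta<1$. From then on only points are blown up, and by (3.2) the sum $\alpha+\beta$ decreases at each step. This contradicts the inequality $\alpha+\beta\ge1$.

So all points are reducible. By Proposition 2.5 b), a neighbourhood of $K$ has a reduction, and it is the required map $\sigma$. $\square$

**Proof of Corollary 1.3.** The preimage is a union of Poisson surfaces. At a tame point such surfaces lie in $\{h=0\}$, by Lemma 2.2 a). This surface is smooth where $P'\ne0$, has normal crossings at a simple point, and is $\{f=0\}$ at a Du Val point. $\square$

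## 6. Appendix. Reduction of integrable 1-forms.

All our constructions depend on $\omega$ only up to a unit. So they apply to integrable 1-forms with values in a line bundle, and Theorem 1.1 takes the following form.

**Theorem 6.1.** *Let $\omega$ be an integrable holomorphic 1-form on $X$ with values in a line bundle, not identically zero on any component. There is a proper bimeromorphic map $\sigma:X'\to X$, with $X'$ as in Theorem 1.1 a), such that $\sigma^*\omega$ is divisible by the Jacobian of $\sigma$. The quotient does not vanish at the singular points of $X'$, and each of its zeros is a simple point or a Du Val point.*

If $\omega$ vanishes in codimension at least 2 and defines the foliation $\mathcal F$, the divisibility means that
$$K_{\mathcal F'}+D=\sigma^*K_{\mathcal F}$$
for an effective exceptional divisor $D$. This divisor contains all noninvariant exceptional surfaces, because they are Poisson. For algebraic foliations, modifications with this property were constructed by Cascini and Spicer [CS] by means of the minimal model program; their ambient space is allowed to have log terminal singularities. By Theorem 6.1, over a smooth threefold the ambient space can be kept smooth along all singularities of the foliation, if one works with analytic modifications.
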